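# The roughening transition of the integer-valued random-field Gaussian free field in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Külske and Orlandi showed that in two dimensions a random field overcomes arbitrarily strong pinning. In three dimensions, Dario, Harel and Peled proved that the integer-valued random-field Gaussian free field is localized at low temperature and weak disorder, and conjectured a roughening transition. We prove this conjecture for Gaussian disorder. The surface is rough whenever the disorder strength satisfies $\lambda\ge Ce^{-c/\beta}$. This covers strong disorder at every temperature, including zero, and arbitrarily weak disorder at high temperature. In this regime we determine the order of the heights and the scaling limit. The result holds for every even periodic pinning, uniformly in its strength.

## 1. Introduction

Let $\Lambda_L=\{-L,\dots,L\}^3$, and let $(\eta_x)$ be independent standard Gaussian variables. Let $\nu$ be a nonzero, even, $1$-periodic Radon measure on $\mathbb R$. We study

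$$
\mu_L^\eta(d\phi)\propto\exp\Big(-\beta\Big[\tfrac12\sum_{x\sim y}(\phi_x-\phi_y)^2-\lambda\sum_x\eta_x\phi_x\Big]\Big)\prod_{x\in\Lambda_L}\nu(d\phi_x),
$$

with $\phi=0$ outside $\Lambda_L$. Thermal averages are written $\langle\cdot\rangle$.

Counting measure on $\mathbb Z$ gives the integer-valued random-field Gaussian free field. The choice $\nu=d\phi+z\sum_n\delta_n$ gives the Gaussian model of Külske and Orlandi [KO], with its $\delta$-pinning repeated at every integer height. The choice $\nu=e^{z\cos2\pi\phi}d\phi$ gives the sine-Gordon model in a random field.

### Previous results

Külske and Orlandi proved that in $d=2$ no pinning at height zero can localize a random-field interface. They also showed that in $d\ge3$ strong pinning fixes most sites.

Dario, Harel and Peled [DHP] proved the following.

- Unpinned real-valued surfaces have heights of order $\sqrt L$ in $d=3$.
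- The integer-valued surface is always delocalized in $d\le2$.
- In $d\ge3$ there are $\beta_1,\lambda_1>0$ such that the integer-valued surface satisfies
$$\sup_L\mathbb E\langle\phi_0^2\rangle<\infty\qquad\text{for }\beta>\beta_1,\ \lambda<\lambda_1.\tag{1}$$

They left strong disorder and high temperature open. They conjectured a roughening transition in $d=3$, "with delocalization occurring at least in the low-temperature and strong disorder regime".

Disorder-driven roughening was predicted for related models in [BG, EN]. Localized phases of such models were constructed in [BK, BGP]. Delocalization and a Gaussian limit were recently proved for one-dimensional long-range chains, for exponents at which the chain is rough for all $\beta$ and $\lambda$ [CDFL]. To my knowledge, no delocalization result was known for the integer-valued model in $d=3$.

### The new result

Let $g_L$ solve $-\Delta g_L=\eta$ in $\Lambda_L$ with zero boundary values, where $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$.

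**Theorem 1.** There are absolute constants $C_0,c_0>0$ with the following property. Let $\nu$ be as above, $\beta\in(0,\infty)$, and
$$\lambda\ge C_0e^{-c_0/\beta}.$$
Then there is a deterministic $\chi\in[\frac12,2]$ such that, for all large $L$,
$$
\mathbb E\Big\langle\max_{x\in\Lambda_L}|\phi_x-\chi\lambda g_L(x)|^2\Big\rangle\le\lambda^2L^{1-1/200}.
$$
For integer heights the same holds for the ground state, $\beta=\infty$.

The field $g_L$ is an explicit Gaussian field of order $\sqrt L$. Its scaling limit and (1) give the following.

**Corollary 2.** In the regime of Theorem 1, $L^{-1/2}\phi_{\lfloor Lx\rfloor}$ converges in annealed law, in the uniform topology, to $\chi\lambda\int G(x,y)\,\xi(dy)$. Here $G$ is the Dirichlet Green function of $(-1,1)^3$ and $\xi$ is white noise. Moreover,
$$\mathbb E\langle\phi_0^2\rangle\sim\chi^2\lambda^2L\int G(0,y)^2\,dy.$$
Thus the three-dimensional integer-valued model has a roughening transition in $\lambda$ for each $\beta>\beta_1$. It also has one in $\beta$ for each $0<\lambda<\lambda_1$.

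The second transition is absent without disorder, where the surface is localized at all temperatures [GM]. We do not treat $d=4$ or non-Gaussian disorder, and we do not show that a single curve separates the phases.

### Method

We prove by induction on the scale $\ell$ that the surface lies within $\ell^{1/3}$ of the solution of a linear equation with a renormalized stiffness matrix. The hypothesis at smaller scales gives this bound up to a small loss (Sections 3–5).

The key step is Lemma 10. It shows that the free energy is local up to an error *quadratic* in the deviation from the linear solution. At scale $s$ this error is $s^{5/3}$, smaller than the surface order $s^2$. Locality gives concentration and identifies the mean response, and convexity then recovers the loss (Section 7).

Several ideas come from elsewhere. Comparison with test polynomials is standard in nonlinear homogenization [CSW]. Lemma 8 uses Simon's blow-up argument [S]. Lemma 7 counts bad blocks as in multiscale analysis [FS]. Height bounds are deduced from energy concentration in [DEHP]. The overall scheme follows the philosophy of large-scale regularity [AKM].

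## 2. Preliminaries

### Conventions

We choose, in this order, small absolute constants $\delta$ and $\gamma$, a small $\varepsilon$, a large integer $P$, and a large $\ell_*$. Constants $C,c$ are absolute. In particular they do not depend on $\gamma,\varepsilon,P$, even when they appear in exponents. Prefactors depending on $\varepsilon$ and $P$ are absorbed into small powers of the scale by increasing $\ell_*$.

The norm $\|\cdot\|_P$ is the $L^P$ norm over all randomness, including thermal randomness. We write $\square_s(x)=\{y:|y-x|_\infty\le s\}$, restricted to lattice points where appropriate.

Divide all heights by $\lambda$. The Hamiltonian becomes $\frac12\|\nabla\phi\|^2-(\eta,\phi)$, the period becomes $a=1/\lambda$, and the inverse temperature becomes $b=\beta\lambda^2$. Put $\sigma=\max(1,a,b^{-1/2})$.

For $p\in\mathbb R^3$, the *$p$-model* is the field $\psi$ with this Hamiltonian for which $\psi(x)+p\cdot x$ has the rescaled a priori measure $\nu$. In a cube we allow arbitrary real boundary values $\tau$. There, $\phi=\psi+p\cdot x$ is the $0$-model with the same force $\eta$.

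On the torus $\mathbb T_\ell$ of side $\ell$ we require $p\in(a/\ell)\mathbb Z^3$ and zero total force. We impose $\psi(x_0)\in[0,a)$ at one site. The choice of $x_0$ affects neither the partition function nor the law of the increments.

**Monotonicity.** For a fixed force in a cube, the fields $\psi^\tau$ can be realized simultaneously so that they increase with $\tau$ and satisfy $\psi^{\tau+f}=\psi^\tau+f$ for affine $f$ with coefficients in $a\mathbb Z$. To do this, sample the sites successively by their conditional quantiles, which are monotone by the Holley inequality. Consequently
$$\psi^\tau-\psi^{\tau'}\le\max(\tau-\tau')+a.\tag{2}$$
After enlarging the probability space, the restriction of a larger system to a cube is $\psi^\tau$, where $\tau$ is its random boundary value.

**Single-site bound.** The conditional law of $\psi(x)$ is proportional to $e^{-3b(t-t_0)^2}$ times an $a$-periodic measure. Translating by $na$ gives $\mathbb P(|\psi(x)-t_0|\ge na)\le2e^{-3bn^2a^2}$. Hence
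$$\Delta\psi(x)+\eta_x\ \text{ is sub-Gaussian at scale }a+b^{-1/2}.\tag{3}$$
Here "sub-Gaussian at scale $h$" means $\mathbb P(|X|>th)\le Ce^{-ct^2}$.

### The initial scales

**Lemma 3.** For suitable $C_0,c_0$, the assumption of Theorem 1 gives an $\ell_0\ge\ell_*$ with $\sigma\le\ell_0^{\varepsilon^2}$ and the following property. On every cube or torus of side at most $3\ell_0$, for every force, tilt and boundary condition, the differences $(\psi-\psi^\circ)(x)-(\psi-\psi^\circ)(y)$ are sub-Gaussian at scale $\sigma$. Here $\psi^\circ$ is the real-valued minimizer.

*Proof.* Suppose first that $\beta\le\beta_0$, with $\beta_0$ small. Take $\ell_0=e^{1/(4\beta)}$ and $c_0=\varepsilon^2/8$. Then $\sigma\le\ell_0^{\varepsilon^2}$.

By Poisson summation, the partition function is a fixed multiple of the Gaussian one times
$$1+\sum_{q\ne0}c_q\,e^{-2\pi^2(q,(-\Delta)^{-1}q)/\beta},\qquad|c_q|\le1.$$
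The sum is over integer vectors $q$, neutral on the torus. Since $-\Delta\le12$, this factor is $1+O(\ell_0^3e^{-1/\beta})$, uniformly in the force. The Laplace transform of a height difference is therefore at most three times the Gaussian one. Gaussian height differences have variance at most $C/b$ in three dimensions, which proves the claim.

If $\beta>\beta_0$, take $\ell_0=(a+b^{-1/2})^{-1/4}$. For large $C_0$ we have $\ell_0\ge\ell_*$ and $\sigma=1$. Each difference is a linear combination of the variables (3) with coefficients of $\ell^1$ norm at most $C\ell_0^4$. ∎

### Gaussian profiles

For a symmetric matrix $A$ put $\mathcal L_A=\sum A_{ij}\partial_i\partial_j$. Realize $\eta_x$ as the integral of a white noise $\xi$ over the unit cell centred at $x$. For $|A-I|\le\frac12$, let $w=w^A$ solve
$$-\mathcal L_Aw=\xi$$
modulo constants. On $\mathbb R^3$ this is the Gaussian field with stationary increments and spectral density $(\omega\cdot A\omega)^{-2}$. On a torus we first subtract the mean of $\xi$.

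Fix a smooth radial probability density $\zeta$ supported in $|x|\le\frac12$. For a white noise $\mathcal W$ and an interval $I\subset(0,\infty)$, set
$$w_I(x)=c_A\int_I\!\int\zeta\big(A^{-1/2}(x-y)/t\big)\,t^{-3/2}\,\mathcal W(dy,dt),\tag{4}$$
periodizing the kernel on a torus. By scaling of the spectral density, $c_A$ can be chosen so that $w_{(0,\infty)}$ has the law of $w$.

Thus $w=w_{<S}+w_{>S}$ with independent terms. The first has range at most $2S$ and spectral density comparable to $\min(S^4,|\omega|^{-4})$. We use the following standard Gaussian bounds.

- For $j\ge1$, $\sup_{\square_S}|\nabla^jw_{>S}|$ is sub-Gaussian at scale $S^{1/2-j}$.
- $\operatorname{osc}_{\square_s}w$ is sub-Gaussian at scale $\sqrt s$.
- With the same $\xi$, $\operatorname{osc}_{\square_s}(w^A-w^{A'})$ is sub-Gaussian at scale $|A-A'|\sqrt s$.

The first two bounds persist if part of the noise in (4) is removed.

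The Cameron–Martin norm of $f$ relative to $w_{<S}$ is comparable to $\|\nabla^2f\|_{L^2}+S^{-2}\|f\|_{L^2}$. For events, and for functionals with values in $[0,1]$, the law shifted by $f$ satisfies
$$\mathbb P_f(E)\le e^{\|f\|^2/2}\,\mathbb P(E)^{1/2},\tag{5}$$
$$\mathbb P_f(E)\le s\,\mathbb P(E)+e^{-c\log^2s}\qquad\text{if }\|f\|\le C\text{ and }s\text{ is large}.\tag{6}$$
The first is Cauchy–Schwarz. For the second, split according to whether the density exceeds $s$.

A *profile* $W$ is a linear combination of smooth functions and pieces of (4). Its force is
$$\eta^W_x=-\int_{\text{cell of }x}\mathcal L_AW,$$
understood as a stochastic integral for the Gaussian terms. It is linear and local in $W$. Its sum is zero if $W$ is periodic or compactly supported. The force of $w^A$ is $\eta$, minus its mean on a torus.

### The induction statement

Call $A$ *good for $(\ell,p)$* if $|A-I|\le\frac12$ and
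$$\big\|\operatorname{osc}_{\mathbb T_\ell}(\psi-w^A)\big\|_P\le\ell^{1/3}.\tag{7}$$
Here $\psi$ has the force of $w^A$, and its tilt is the point of $(a/\ell)\mathbb Z^3$ nearest to $p$, with a fixed rule for ties.

**Theorem 4.** For every dyadic $\ell\ge\ell_0^\varepsilon$ and every $p$ there is a good matrix $A_\ell(p)$. For $\ell\le\ell_0$ we may take $A_\ell(p)=I$.

The case $\ell\le\ell_0$ follows from Lemma 3, because the lattice solution of $-\Delta g=\eta$ and $w^I$ differ at each site by a Gaussian variable of bounded variance. This is a consequence of Plancherel's formula. On $[-\pi,\pi]^3$ the two multipliers differ by $O(1)$. The other frequencies contribute at most $C\int_{[-\pi,\pi]^3}|\omega|^{-2}+C\int_{|\omega|\ge\pi}|\omega|^{-4}$, or the corresponding sums on a torus.

## 3. From tori to cubes

Call a random profile *standard at radius $s$* if on $\square_{3s}$ it has the form $w_{<S}+u$ with $S=s^{1+\varepsilon}$, where $u$ is independent of $w_{<S}$ and
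$$|\nabla^ju|\le Cs^{1/2-j}\qquad(j=1,2)$$
except with probability $e^{-c\log^2s}$. The ambient space is $\mathbb R^3$ or a torus of side at least $10S$. The field $w$ itself is standard.

Let $W,W'$ be standard, and let $f\in[0,1]$ be a functional of the profile on $\square_s$ modulo constants. Then
$$\mathbb Ef(W)\le2s\,\mathbb Ef(W')+e^{-c\log^2s}.\tag{8}$$
Indeed, given $u$ and $u'$ satisfying the bounds, a cutoff of $u-u'-(u-u')(0)$ has bounded Cameron–Martin norm. Apply (6) and average.

Let $\mathcal Q_s$ be the set of polynomials $q$ of degree at most two with
$$\mathcal L_Aq=0,\qquad|\nabla q(0)|\le s^{-1/2},\qquad|\nabla^2q|\le s^{-3/2}.$$
The constant term is arbitrary. For the $p$-model in $\square_s$ with force $\eta^W$, define
$$D_s(W)=\sup_{q\in\mathcal Q_s}\max_{\square_s}|\psi^{W+q}-W-q|.$$

**Lemma 5.** Let $s\ge\ell_0^{\varepsilon/2}$. Suppose the norm in (7) is at most $H$, where $H\ge\sigma$, on a torus of side $\ell'\in[10s^{1+\varepsilon},100s^{1+\varepsilon}]$. Then every standard $W$ satisfies
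$$\mathbb P(D_s(W)>t)\le(s^\varepsilon H/t)^P+e^{-c\log^2s}.$$

*Proof.* Restrict the torus system to $\square_s$ and use (2). This gives $\max|\psi^w-w|\le\operatorname{osc}(\psi-w)+Ca$, where $Ca$ includes the rounding of the tilt.

For fixed $q\in\mathcal Q_s$, the profile $W+q$ is standard and has the same force as $W$. So (8) transfers the tail bound to it. By (2), up to an error $C\sigma$ it suffices to consider a net of $s^C$ polynomials. Take a union bound and use $P\gg1/\varepsilon$. ∎

**Lemma 6.** Let $\ell\ge\ell_0^\varepsilon$. If $A$ is good for $(\ell,p)$, and $A'$ is good for $(\ell,p)$ or $(2\ell,p)$, then $|A-A'|\le\ell^{-1/6+3\varepsilon}$.

*Proof.* Take $s=\lfloor(\ell/20)^{1/(1+\varepsilon)}\rfloor$. On $\mathbb R^3$ put $Z=w^{A'}-w^A$ and $d=|A-A'|$. The two profiles have the same force. By Lemma 5 and (2), with probability at least $1-1/s$,
$$Z(0)-\max_{\partial\square_s}Z\le C\ell^{1/3+2\varepsilon}.\tag{9}$$

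For $E\ne0$, the operator $\mathcal L_E$ maps homogeneous quartics onto homogeneous quadratics. Indeed, its adjoint for the Fischer inner product is multiplication by $x\cdot Ex$, which is injective. By compactness there is a quartic $f_0$ with coefficients bounded by $C$ and $\mathcal L_{A-A'}f_0=-d|x|^2$.

Let $f$ be $Ks^{-3/2}f_0$, cut off smoothly outside $\square_{2s}$. Shift $\xi$ by $-\mathcal L_A\mathcal L_{A'}f$, which has $L^2$ norm at most $CK$. This adds $-Kds^{-3/2}|x|^2$ to $Z$ on $\square_s$. By (5), inequality (9) still holds with probability at least $0.9$ after the shift. Before the shift, $\operatorname{osc}Z\le Cd\sqrt s$ with probability at least $0.9$. Thus $(K-C)d\sqrt s\le C\ell^{1/3+2\varepsilon}$. Take $K$ to be a large constant. ∎

**From now until the end of Section 7, fix a dyadic $\ell>\ell_0$ and assume Theorem 4 at all smaller scales.**

Put $A=A_{\ell/2}(p)$. Summing Lemma 6 gives
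$$|A-I|\le\ell_0^{-1/7},\qquad|A-A_{\ell'}(p)|\le C\ell'^{-1/6+3\varepsilon}\quad(\ell'<\ell).\tag{10}$$
With this single matrix $A$, the norm in (7) at side $\ell'$ is therefore at most $\ell'^{1/3+4\varepsilon}$. Lemma 5 now gives, for every $p$ and every standard $W$,
$$\mathbb P(D_s(W)>t)\le(s^{1/3+6\varepsilon}/t)^P+e^{-c\log^2s},\qquad\ell_0^\varepsilon\le s\le\ell^{1-2\varepsilon}.\tag{11}$$

## 4. Excluding large curvature

A *jet* is a polynomial $q$ of degree at most two. Its Hessian is denoted by $Q$. It *touches $\phi$ at $x$ on radius $s$* if $\phi-q$ attains its maximum over $\square_s(x)$ at $x$. Define
$$\mathcal J(\delta',\kappa)=\{q:\operatorname{tr}Q\le-\delta'\max(\kappa,|Q|)\},$$
with no restriction on the slope. Directly from the definition,
$$\mathcal J(\delta',\kappa)+\mathcal J(\delta',\kappa')\subset\mathcal J(\delta',\kappa+\kappa'),\qquad\mathcal J(\delta',\kappa)+\alpha\kappa|x|^2\subset\mathcal J(\delta'-8\alpha,\kappa)\tag{12}$$
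for $0<8\alpha<\delta'\le1$.

We need a barrier. The function $(1+|x|^2)^{-1/4}$ has Laplacian at most $-\frac14(1+|x|^2)^{-5/4}$. Its second and third derivatives are bounded by $C(1+|x|^2)^{-5/4}$. Hence, for suitable absolute constants $C_*,\delta_*$, the function
$$\Phi_r(x)=\big(1+|x|^2/(C_*r)^2\big)^{-1/4}$$
has the following property. For each $y$ it lies, on $\square_r(y)$, below a jet in $\mathcal J(\delta_*,0)$ that agrees with it at $y$. If $|y|_\infty\le2r$, the jet belongs to $\mathcal J(\delta_*,cr^{-2})$. The constant $\delta\le\delta_*$ will be fixed in Lemma 8.

For the $0$-model in $\square_s$ with force $\eta$, put
$$\pi_s(\mathcal J)=\mathbb E\sup_\tau\mu^\tau(\text{some }q\in\mathcal J\text{ touches }\phi\text{ at }0\text{ on radius }s).$$
This is subadditive in $\mathcal J$. By the Gibbs property it decreases in $s$.

**Lemma 7.** Put $n=P^3$ and $\delta_s=\delta/2-s^{-\varepsilon/100}$. For $\ell_0^\varepsilon\le s\le\ell^{1-2\varepsilon}$ and $\kappa\ge s^{-3/2+\varepsilon}$,
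$$\pi_s(\mathcal J(\delta_s,\kappa))\le(\kappa s^{7/4})^{-n}.$$

*Proof.* Note that $\delta_s\ge\delta/4$. Touching implies $\Delta\phi(0)\le-\delta\kappa/4$, so (3) proves the claim when $\kappa>s$.

Suppose $s\le\ell_0$. Normalize a touching jet by $q(0)=\phi(0)$. Then $\tau\le q$, so the real minimizer satisfies
$$\phi^\circ(0)\le\phi(0)-c\kappa s^2+\sum_yG_{\square_s}(0,y)\eta_y.$$
The sum is Gaussian with variance at most $Cs$. By Lemma 3, $\pi_s\le Ce^{-c\kappa^2s^3}$, which suffices.

For $s>\ell_0$ and $\kappa\le s$ we use induction on $s$. Put $r=\lfloor s^{1-\varepsilon/2}\rfloor$.

*Step 1: $\pi_r(\mathcal J(\delta_r,\kappa))\le s^{-10}$.* Jets with $\max(\kappa,|Q|)\ge r^{-3/2+\varepsilon}$ contribute at most $r^{-n/4}$, by induction. Split the others into $O(\log s)$ classes on which $\max(\kappa,|Q|)\in[\kappa',2\kappa']$.

For each class choose a radius $\rho$ with $\kappa'\rho^{3/2}\asymp K\sqrt{\log s}$, where $K$ is a large absolute constant. Then $\sqrt s\le\rho\le r$, so it suffices to bound $\pi_\rho$ of the class.

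Modulo affine functions with coefficients in $a\mathbb Z$, the class has a net of size $s^C$ and accuracy $1$ on $\square_\rho$. By (2), touching under any boundary condition implies $\phi^q(0)\ge q(0)-2-a$ for some $q$ in the net.

Fix such a $q$, with slope $p$, and let $A=A_{\ell/2}(p)$. By (10), there is $c_1\asymp\kappa'$ such that $\tilde q=\frac12x\cdot Qx+c_1|x|^2$ satisfies $\mathcal L_A\tilde q=0$. Applying (2) in the $p$-model, the last event implies
$$D_\rho(w+\tilde q)+\operatorname{osc}_{\square_\rho}w\ge c_1\rho^2-2-2a\ge cK\sqrt{\rho\log s}.$$
The oscillation exceeds half of this with probability at most $s^{-cK^2}$. A cutoff of $\tilde q$ has Cameron–Martin norm at most $CK\sqrt{\log s}$. So (5) and (11) give
$$\mathbb P(D_\rho(w+\tilde q)>\sqrt\rho)\le s^{CK^2-cP}.$$
Choose $K$ and then $P$ large. A union bound completes the step.

*Step 2: few holes.* Call $y\in\square_{s/2}$ a *hole* if a jet in $\mathcal J(\delta_r,\kappa)$ touches $\phi$ at $y$ on radius $r$. Put
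$$\alpha=s^{-\varepsilon/50},\qquad\kappa_1=c\alpha\kappa(s/r)^2/n.$$
Call $y$ *deep* if the jet can be taken in $\mathcal J(\delta_r,\kappa_1)$.

The next two bounds hold for $\mathbb E\sup_\tau\mu^\tau$. By the Gibbs property and independence of the forces, the probability of $n$ holes at mutual $\ell^\infty$ distances greater than $2r$ is at most $(Cs^{-7})^n$. Next, $\kappa_1\ge r^{-3/2+\varepsilon}$ and $\kappa_1r^{7/4}\ge s^{\varepsilon/10}\kappa s^{7/4}$. By induction, the probability of a deep hole is at most $Cs^{3-\varepsilon n/10}(\kappa s^{7/4})^{-n}$.

Since $\kappa\le s$, the two bounds sum to at most $(\kappa s^{7/4})^{-n}$.

*Step 3: the barrier.* Suppose neither event occurs. Then the holes are covered by fewer than $n$ cubes $\square_{2r}(x_i)$. Suppose also that $q\in\mathcal J(\delta_s,\kappa)$ touches $\phi$ at $0$ on radius $s$. Set
$$\Psi=q+\alpha\kappa|x|^2+\frac{\alpha\kappa s^2}{4n}\sum_i\Phi_r(x-x_i).$$
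Comparison with the value at $0$ shows that $\phi-\Psi$ attains its maximum over $\square_s$ at a point $y$ with $|y|\le s/2$.

Since $\delta_s-8\alpha\ge\delta_r$, (12) and the barrier property show that $y$ is a hole. It therefore lies in some $\square_{2r}(x_i)$. The jet contributed by that barrier then makes $y$ deep, a contradiction. ∎

By symmetry the lemma also applies to $-\phi$.

## 5. An a priori Hölder estimate

**Lemma 8.** There is an absolute $\delta\in(0,\delta_*]$ with the following property. Let $v:\mathbb T_\ell\to\mathbb R$ satisfy $|\Delta v|\le\Theta$. Suppose no jet with
$$\operatorname{tr}Q\le-\delta|Q|,\qquad|\nabla q(x)|\le s|Q|/\delta,\qquad|Q|\ge\Theta s^{-5/3}\tag{13}$$
touches $v$ or $-v$ at any $x$ on any radius $1\le s\le\ell/4$. Then $|v(x)-v(y)|\le\delta^{-1}\Theta|x-y|^{1/3}$.

*Proof.* Otherwise take counterexamples, on arbitrary tori, with $\delta\to0$. Normalize their Hölder seminorms to $1$, so that $\Theta\to0$. Lift them to $\mathbb Z^3$. Translate so that $v(0)=0$ and the seminorm is attained between $0$ and a point at distance $d$.

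If $d$ stays bounded, a subsequence converges to a nonconstant discrete harmonic function of sublinear growth. This is impossible.

If $d\to\infty$, a subsequence of $d^{-1/3}v(d\,\cdot)$ converges locally uniformly to a nonconstant $\frac13$-Hölder function $V$. Suppose $\pm V-q$ had a strict local maximum for a jet with $\operatorname{tr}Q<0$. The rescaled jets would then touch $\pm v$ on a radius that is a small multiple of $d$, and would eventually satisfy (13). Hence $V$ is harmonic in the viscosity sense, and so harmonic. This contradicts Liouville's theorem. ∎

Fix $p\in(a/\ell)\mathbb Z^3$, and write $A=A_{\ell/2}(p)$ and $\mathcal L=\mathcal L_A$. For a profile $W$ on $\mathbb T_\ell$, let $\langle\cdot\rangle_W$ denote the $p$-model with force $\eta^W$. Extend $\psi$ to be constant on cells, and put $v=\psi-W$.

Let $N$ be the smallest number $N\ge\ell^\varepsilon$ such that
$$\operatorname{osc}_{\square_s(x)}v\le Ns^{1/3}\qquad\text{for all }x\text{ and all }s\ge1.$$
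Put $N^*(W)=\langle N^P\rangle_W^{1/P}$.

An event is *negligible* if its probability is at most $\ell^{-cP^2}$. By (3), all heights and free-energy differences below have $L^{2P}$ norms at most $\ell^C$. Negligible events can therefore be discarded in moment estimates. A maximum over $\ell^C$ variables costs a factor at most $\ell^\varepsilon$ in $L^P$.

Call $u$ *$R$-smooth* if $|\nabla^ju|\le C\ell^\varepsilon R^{1/2-j}$ for $j=1,2,3$. The field $w_{>R}$ is $R$-smooth off a negligible event.

**Proposition 9.** Let $\sqrt\ell\le R\le\ell$ and $m=\ell^{1+\varepsilon}/R$. Let $W=w_{<R}+u+f$, where $u$ and $f$ are deterministic, $u$ is $R$-smooth, and $f$ has Cameron–Martin norm at most $C$. Then
$$\|N\|_P\le m^C,\qquad N\le m^C\ell^{1/6}\ \text{ off a negligible event}.$$
Taking $R=\ell$ and conditioning on $w_{>\ell}$, these bounds hold for $W=w+f$ with $m=\ell^\varepsilon$.

*Proof.* By (6) we may take $f=0$. Then $W$ is standard around every point at every radius in $[\ell^\varepsilon,\ell/m^3]$. Let $\Theta_1$ be the maximum of $D_s/s^{1/3}$ over these centres and radii, and put
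$$\Theta=m^{40}\min(1+\Theta_1,\ell^{1/6}).$$
By (11), $\|\Theta\|_P\le m^C$.

Off a negligible event, $|\Delta v|\le C\ell^\varepsilon$ on the lattice and $\operatorname{osc}_{\square_s(x)}W\le C\ell^\varepsilon\sqrt s$ for all $x$ and $s\ge1$. It therefore suffices to verify the touching hypothesis of Lemma 8. The argument is the same for both signs.

Suppose a jet satisfying (13) touches $v$ at $x$ on radius $s$. Then $\delta|Q|\le|\Delta v(x)|\le Cm$, which forces $s\ge m^{22}$.

*Case 1: $|Q|\ge m^7s^{-3/2}$.* Put $s_1=\lfloor s/m^3\rfloor$. Then $|Q|s_1^2\ge cm^{5/2}\sqrt{s_1}$, which is much larger than the oscillation of $W$ on $\square_{s_1}(x)$. So
$$\psi-q-\tfrac\delta{16}|Q|\,|\cdot-x|^2$$
attains its maximum over that cube within distance $s_1/2$ of $x$.

It follows that a jet in $\mathcal J(\delta/2,\rho^{-3/2+\varepsilon})$ touches $\psi+p\cdot y$ on radius $\rho=\lfloor s_1/2\rfloor$. By Lemma 7 and (8), the union of these events over all centres and radii is negligible.

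*Case 2: $|Q|<m^7s^{-3/2}$.* This is incompatible with (13) if $\Theta=m^{40}\ell^{1/6}$. So we may assume $\Theta\ge m^{40}\Theta_1$.

Put $s_2=\lfloor s/m^{16}\rfloor$. Choose $c_1\asymp|Q|$ so that $\tilde q=q+c_1|\cdot-x|^2$ is $\mathcal L$-harmonic. By (13), $\tilde q\in\mathcal Q_{s_2}$, centred at $x$. Adjust its constant so that $\psi=W+\tilde q$ at $x$.

On $\partial\square_{s_2}(x)$ we have $\psi\le W+\tilde q-c_1s_2^2$. Monotonicity gives $c_1s_2^2\le D_{s_2}$. Thus $|Q|\le Cm^{27}\Theta_1s^{-5/3}$, contradicting (13). ∎

## 6. Locality of the free energy

Let $F(W)=-b^{-1}\log Z(W)$, where $Z(W)$ is the torus partition function.

Fix a smooth function $\theta$ supported in $2<|y|_\infty<8$. Require it to equal $1,0,-1$ on $|y|_\infty=3,5,7$ respectively. Given a lattice point $z$ and an integer $s\le\ell/100$, put $\theta_s=\theta((\cdot-z)/s)$. For $T\le\sqrt s$, the function $T\theta_s$ has bounded Cameron–Martin norm relative to $w_{<R}$ whenever $s\le CR$.

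**Lemma 10.** Let $W_1-W_2$ be constant on $\square_{10s}(z)$. Let $k$ be a profile supported in $\square_s(z)$ with $|k|\le K\sqrt s$ and $|\eta^k|\le Ks^{-3/2}$, where $K\ge1$. Let $\mathcal N$ be the maximum of $N^*(W_i+jk+T\theta_s)$ over $i\in\{1,2\}$, $j\in\{0,1\}$, and $T$ zero or dyadic in $[1,\sqrt s]$. Then
$$\big|F(W_1+k)-F(W_1)-F(W_2+k)+F(W_2)\big|\le CK^2\mathcal N^2s^{5/3}.$$

*Proof.* Suppose first that $\sqrt s<40\mathcal Ns^{1/3}$. The free energy is concave in the force. So $F(W_i+k)-F(W_i)$ lies between the values of $-(\eta^k,\langle\psi\rangle)$ at the two endpoints. Since $\eta^k$ has zero sum, both values equal
$$-(\eta^k,W_i)+O\big(Ks^{3/2}(\mathcal Ns^{1/3}+K\sqrt s)\big).$$
The first term does not depend on $i$, and the error has the required size.

Otherwise choose a dyadic $T\in[20\mathcal Ns^{1/3},40\mathcal Ns^{1/3}]$. Let $E(U)$ be the event $\operatorname{osc}_{\square_{9s}(z)}(\psi-U)\le T/4$. For each profile $U$ in the definition of $\mathcal N$, it has probability at least $\frac12$ under $\langle\cdot\rangle_U$.

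Put $U=W_1+k$ and $U'=U+T\theta_s$. Their Hamiltonians differ by $T\int\psi\,\mathcal L\theta_s$. This quantity varies by at most $CT^2s$ over $E(U)\cup E(U')$. The density of $\langle\cdot\rangle_{U'}$ with respect to $\langle\cdot\rangle_U$ is at most $2$ somewhere on $E(U)$. It is therefore at most $2e^{CbT^2s}$ on $E(U')$, and
$$\langle1_{E(U')}\rangle_U\ge\tfrac14e^{-CbT^2s}.\tag{14}$$

Choose the normalizing site $x_0$ with $|x_0-z|_\infty=5s$. Let $\psi\in E(U')$ and $\psi'\in E(W_2)$. Since $a\le T/2$,
$$\psi\ge\psi'\ \text{ on }\partial\square_{3s}(z),\qquad\psi\le\psi'\ \text{ on }\partial\square_{7s}(z).\tag{15}$$
Only the oscillation constraints on the closed collar between these two shells are needed for (15). Keep those constraints and integrate out all sites off the collar.

The four systems in the statement have the same Hamiltonian on the collar. It satisfies
$$H(\psi\vee\psi')+H(\psi\wedge\psi')\le H(\psi)+H(\psi').$$
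By (15), $\psi\vee\psi'$ agrees with $\psi$ on the inner shell and with $\psi'$ on the outer shell. It thus inherits the inner weight of $W_1+k$ and the outer weight of $W_2$. These are the weights of the system $W_2+k$. Similarly, $\psi\wedge\psi'$ inherits the weights of $W_1$.

The four functions theorem [AD, KR] states that, for nonnegative functions and a product measure on $\mathbb R^n$, the inequality $f_1(x)f_2(y)\le f_3(x\vee y)f_4(x\wedge y)$ implies $\int f_1\int f_2\le\int f_3\int f_4$. With (14) it gives
$$\tfrac18e^{-CbT^2s}Z(W_1+k)Z(W_2)\le Z(W_2+k)Z(W_1).$$
Take logarithms and use $b^{-1}\le T^2$. Exchanging $W_1$ and $W_2$ gives the other inequality. ∎

## 7. The induction step

Choose a dyadic $R\asymp\ell^{1-\gamma}$. Put
$$M=\ell/R,\qquad M_0=M^{1/100},\qquad m=\ell^\varepsilon M,\qquad t_*=\sqrt\ell/M_0^2.$$
A *test function* $h$ is $\cos(\omega\cdot x)$ or $\sin(\omega\cdot x)$, with $\omega\in(2\pi/\ell)\mathbb Z^3$ and $0<|\omega|\le M_0/\ell$. For $|t|\le t_*$, the function $th$ is $R$-smooth and has bounded Cameron–Martin norm relative to $w_{<\ell}$.

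For smooth $f$ define
$$\Gamma(W,f)=F(W+f)-F(W)-\int W\mathcal Lf-\tfrac12\int f\mathcal Lf.$$
Differentiation and direct substitution give
$$\Gamma(W,f)=\int_0^1\!\!\int\langle v\rangle_{W+tf}\,\mathcal Lf\,dx\,dt,\qquad\Gamma(W,f+g)=\Gamma(W,f)+\Gamma(W+f,g).\tag{16}$$

### The mean response

**Lemma 11.** There is a deterministic symmetric matrix $B$, with $|B|\le1$, such that for every deterministic $R$-smooth $u$ and every test function $h$,
$$\mathbb E\int\langle v\rangle_{w_{<R}+u}\,\mathcal Lh=\int u\,\mathcal L_Bh+O(\ell^{4/3-1/100}).$$

*Proof.* Put $r=\lfloor\ell^{19/20}\rfloor$ and $\zeta_r=r^{-3}\zeta(\cdot/r)$. For a lattice point $x$ let
$$j_x(u)=\mathbb E\int\langle v\rangle_{w_{<R}+u}\,\mathcal L\zeta_r(\cdot-x).$$
Lattice translations change the $p$-model only by a constant shift of the heights. It is therefore enough to study $j=j_0$.

*Localization.* Fix an even cutoff $\kappa_r$ equal to $1$ on $\square_{10r}$ and supported in $\square_{20r}$. Put $u'=\kappa_r(u-u(0))$.

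The Cameron–Martin norm of $\zeta_r$ is comparable to $r^{-7/2}$. Let $e$ be its unit multiple, so that $|e|\le C\sqrt r$ and $|\nabla^2e|\le Cr^{-3/2}$. Write $w_{<R}=w^\perp+Ze$, where $Z$ is standard Gaussian and independent of $w^\perp$.

Let $W=w_{<R}+u$. Gaussian integration by parts, followed by the reflection $Z\mapsto-Z$, gives
$$\mathbb E\int\langle v\rangle_W\,\mathcal Le=\mathbb E\big[Z\,\Gamma(w^\perp+u,Ze)\big]=-\tfrac12\mathbb E\big[Z\,\Gamma(W,-2Ze)\big].$$
The same identity holds with $u'$ in place of $u$. Apply Lemma 10 to these two profiles, with $k=-2Ze$. Adding $k$ preserves their laws, so Proposition 9 bounds $\mathcal N$. We obtain
$$|j(u)-j(u')|\le m^Cr^{5/3-7/2}=m^Cr^{-11/6}.\tag{17}$$

*Expansion.* Write $u'=u_1+u_2+u_3$. The three terms are $\kappa_r$ times the linear term, the quadratic term and the remainder of the Taylor expansion of $u$. Their Cameron–Martin norms satisfy
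$$\|u_i\|\le C\ell^\varepsilon(r/R)^{i-1/2}\ll1.$$

The map $f(y)\mapsto-f(-y)$ preserves the $p$-model, because $\nu$ is even. It also preserves $u_1$ and the law of $w_{<R}$. It reverses the sign of $\int v\,\mathcal L\zeta_r$. Hence $j(u_1)=0$.

Put $J=\int\langle v\rangle_{w_{<R}}\mathcal L\zeta_r$, so that $\|J\|_2\le m^Cr^{-5/3}$. Let $\mathcal I(f)$ be the Wiener integral of a Cameron–Martin vector $f$, and let $\mathcal E(f)=e^{\mathcal I(f)-\|f\|^2/2}$. Then $j(f)=\mathbb E[J\mathcal E(f)]$. For vectors of norm at most $1$,
$$\|\mathcal E(f+g)-\mathcal E(f)-\mathcal I(g)\|_2\le C\|g\|(\|f\|+\|g\|).$$
Taking $f=u_1$ and $g=u_2+u_3$ gives
$$j(u')=\mathbb E[J\,\mathcal I(u_2)]+O(m^Cr^{1/3}R^{-2}).$$
The main term is a linear function of $\nabla^2u(0)$. Write it as $\mathcal L_Bu(0)$. Then $|B|\le m^Cr^{-1/6}$.

We have $r^{-11/6}\asymp\ell^{-5/3-3/40}$ and $r^{1/3}R^{-2}\asymp M^2\ell^{-5/3-1/60}$. Fix $\gamma$ so small that every factor $m^C$ in this proof is at most $\ell^{1/200}$. Then $|B|\le1$, and (17) gives
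$$j_x(u)=\mathcal L_Bu(x)+O(\ell^{-5/3-1/100}).$$

*Summation.* Multiply by $h(x)$ and sum over $x$. By Poisson summation,
$$\sum_xh(x)\zeta_r(\cdot-x)=\hat\zeta(r\omega)h+O(r^{-10})\quad\text{in }C^2,$$
and $\hat\zeta(r\omega)=1+O(r^2/R^2)$. Replacing this function by $h$ costs at most $m^C\ell^{4/3}r^2/R^2$. Replacing $\sum h\mathcal L_Bu$ by an integral costs at most $m^C\sqrt\ell$. Both errors are within the stated bound. ∎

### Fluctuations

**Lemma 12.** For a test function $h$ and $|t|\le t_*$,
$$\Gamma(w,th)-\mathbb E[\Gamma(w,th)\mid w_{>R}]=X_t+tY_t,$$
where
$$\|X_t\|_{P/2}\le\ell^{5/3+C\varepsilon}M^{-1/6},\qquad\|Y_t\|_P\le\ell^{4/3+C\varepsilon}M_0M^{-5/6}.$$

*Proof.* Split the noise in (4) that defines $w_{<R}$ into independent blocks. For each dyadic $s\in[1,R]$, use spatial cubes of side $s$ and the scale interval $(s/2,s]$, or $(0,1]$ when $s=1$. There are $(\ell/s)^3$ blocks at scale $s$.

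Resampling one block replaces $w$ by $w+k$, which has the same law. The profile $k$ is supported in some $\square_{2s}(z)$. Off a negligible event, $|k|\le\ell^\varepsilon\sqrt s$ and $|\eta^k|\le\ell^\varepsilon s^{-3/2}$.

Write $h=h_1+h_2$, where $h_1$ is $h-h(z)$ times a cutoff at scale $s$ that equals $1$ on $\square_{20s}(z)$. Then $h_2$ is constant on that cube, and $|\nabla^2h_1|\le CM_0/(\ell s)$. Both $th_1$ and $th_2$ have bounded Cameron–Martin norm. By (16),
$$\Gamma(w,th)=\Gamma(w,th_2)+\Gamma(w+th_2,th_1).$$

Since $\int k\mathcal Lh_2=0$, the change in the first term under resampling is the mixed difference of Lemma 10. By Proposition 9, its $L^{P/2}$ norm is at most $\ell^{C\varepsilon}s^{5/3}$. By (16) and Proposition 9, the second term has $L^P$ norm at most $|t|\ell^{C\varepsilon}M_0s^{7/3}/\ell$, both before and after resampling.

Now reveal the blocks successively, starting from $w_{>R}$. Each martingale increment is a conditional expectation of a resampling difference. Split it into the two parts above and centre each with respect to the past. This produces two martingales, whose final values we call $X_t$ and $tY_t$. The Burkholder and Minkowski inequalities give
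$$\|X_t\|_{P/2}^2\le\ell^{C\varepsilon}\sum_s(\ell/s)^3s^{10/3}\le\ell^{3+C\varepsilon}R^{1/3},$$
$$\|Y_t\|_P^2\le\ell^{C\varepsilon}M_0^2\sum_s(\ell/s)^3s^{14/3}\ell^{-2}\le\ell^{1+C\varepsilon}M_0^2R^{5/3}.$$
These are the stated bounds. ∎

### Proof of Theorem 4

In the system with profile $w$, put
$$V=\int v\,\mathcal Lh-\int w_{>R}\,\mathcal L_Bh.$$
By the definition of $\Gamma$,
$$b^{-1}\log\langle e^{-btV}\rangle=-\Gamma(w,th)+t\int w_{>R}\mathcal L_Bh-\tfrac12t^2\int h\mathcal Lh.$$
By (16) and Lemma 11, off a negligible event,
$$\mathbb E[\Gamma(w,th)\mid w_{>R}]=t\int w_{>R}\mathcal L_Bh+O\big(t^2M_0^2\ell+|t|\ell^{4/3-1/100}\big).$$

Let $X$ and $Y$ be the maxima of $|X_{\pm t}|$ and $|Y_{\pm t}|$ over dyadic $t\in[1,t_*]$. Since $b\ell\ge\sqrt\ell$, the exponential Chebyshev inequality shows that, off a negligible event, all these $t$ satisfy
$$|V|\le CtM_0^2\ell+X/t+Y+C\ell^{4/3-1/100}.$$

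If $\sqrt{X/\ell}\le t_*$, choose $t\asymp\max(1,\sqrt{X/\ell})$. Otherwise use the second bound of Proposition 9, which gives
$$|V|\le M_0^2\ell^{3/2+C\varepsilon}\le\ell^{C\varepsilon}M_0^4\sqrt{X\ell}.$$
Combining the two cases with Lemma 12, and taking $\varepsilon\ll\gamma$, we get
$$\|V\|_P\le\ell^{4/3+C\varepsilon}M_0^4M^{-1/12}\le\ell^{4/3}M_0^{-4}.\tag{18}$$

We next improve the bound on $B$. For $|\omega|\le10/\ell$, Proposition 9 gives $\|\int v\mathcal Lh\|_P\le\ell^{4/3+C\varepsilon}$. The Gaussian variable $\int w_{>R}\mathcal L_Bh$ has standard deviation at least $c|\omega\cdot B\omega|\ell^{7/2}$. Apply (18) with $\ell\omega/2\pi$ equal to each coordinate vector and to each sum of two distinct ones. This yields
$$|B|\le\ell^{-1/6+C\varepsilon}.\tag{19}$$

Set $A'=A-B$ and $v'=\psi-w^{A'}$, using the same white noise. In Fourier variables, $\hat w^{A'}=\frac{\omega\cdot A\omega}{\omega\cdot A'\omega}\hat w$. Therefore
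$$\int v'\mathcal Lh=V-\int w_{<R}\mathcal L_Bh+O(|B|)\int w\,\mathcal L_Bh.$$
The last two terms are Gaussian, with standard deviations at most $C|B|M_0^2M^{-2}\ell^{3/2}$ and $C|B|^2\ell^{3/2}$. By (18) and (19), every Fourier coefficient of $v'$ with $0<|\omega|\le M_0/\ell$ satisfies
$$\Big\|\ell^{-3}\int v'e^{-i\omega\cdot x}\Big\|_P\le C\ell^{1/3}M_0^{-4}.$$
There are at most $CM_0^3$ such frequencies.

By Proposition 9 and (19), $\operatorname{osc}_{\square_s(x)}v'\le N's^{1/3}$ for all $x$ and $s\ge1$, with $\|N'\|_P\le\ell^{C\varepsilon}$. Convolve $v'$ with a Schwartz kernel at scale $\ell/M_0$ that has integral $1$ and Fourier support in $|\omega|\le M_0/\ell$. This changes $v'$ by at most $CN'(\ell/M_0)^{1/3}$. Hence
$$\|\operatorname{osc}v'\|_P\le C\ell^{1/3}M_0^{-1}+\ell^{1/3+C\varepsilon}M_0^{-1/3}\le\ell^{1/3}.$$
By (10) and (19), $|A'-I|\le\frac12$. So $A'$ is good for $(\ell,p)$, and the induction is complete. ∎

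## 8. Proof of Theorem 1

By Lemma 6, $A_\ell(0)$ converges to a matrix $A$ with $|A-I|\le\ell_0^{-1/7}$. Symmetries of the cube map good matrices for $(\ell,0)$ to good matrices. By Lemma 6 again, $A$ is invariant under them. Thus $A=\chi^{-1}I$ with $\chi\in[\frac12,2]$.

The derivation of (11) now applies with this $A$, with $p=0$, and for all $s\ge\ell_0^\varepsilon$. Take $w=w^A=\chi w^I$ on $\mathbb R^3$, with $w(0)=0$.

After shifting $L$ by one, we may work with zero boundary values on $\partial\square_L$. Put
$$\rho=\lfloor L^{0.99}\rfloor,\qquad s=\lfloor L^{0.95}\rfloor,\qquad\kappa=L^{-1.51}.$$
Let $g'$ be the lattice solution of $-\Delta g'=\eta$ with zero values on $\partial\square_{L+\rho}$. Let $g_\infty$ be the whole-lattice solution with stationary increments and $g_\infty(0)=0$. Define
$$U=\chi(g_\infty-g'),\qquad W=w-U.$$
The function $U$ is discrete harmonic inside $\square_{L+\rho}$.

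For $x\in\partial\square_L$, comparison with a half-space bounds the Green function of $\square_{L+\rho}$ by $C\min(d^{-1},\rho d^{-2})$, where $d=1+|x-y|$. So $\operatorname{Var}g'(x)\le C\rho$. By Gaussian tails, the maximum principle and (11), the following hold with probability at least $1-L^{-100}$:

- $|W-\chi g_L|\le CL^{0.495+\varepsilon}$ on $\square_L$;
- $|U|\le L^{1/2+\varepsilon}$ on $\square_{L+\rho}$;
- $D_s(w)\le L^{0.35}$ for every cube of radius $s$ in $\square_L$.

On this event, let $x$ maximize $f(y)=\phi(y)-W(y)+\kappa|y|^2$ over $\square_L$. We claim that
$$f(x)\le\max_{\partial\square_L}f+\kappa s^2.\tag{20}$$

Suppose not, and let $z$ be the point of $\square_{L-s}$ nearest to $x$. Every point of $\partial\square_s(z)$ either lies in $\partial\square_L$ or is at distance at least $s$ from $x$. So the function $f-\kappa|\cdot-x|^2$ is larger at $x$ than anywhere on $\partial\square_s(z)$, by at least $\kappa s^2\asymp L^{0.39}$.

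This function equals $\phi-w+U$ plus an affine function of slope at most $C\kappa L$. By interior estimates, the $j$-th differences of $U$ on $\square_L$ are at most $CL^{1/2+\varepsilon}\rho^{-j}$. On $\square_s(z)$, replace $U$ by its harmonic Taylor polynomial of degree two, formed with central differences. The error is at most $CL^{0.38+\varepsilon}$.

We obtain $q\in\mathcal Q_s$, centred at $z$, such that
$$(\phi-w-q)(x)\ge\max_{\partial\square_s(z)}(\phi-w-q)+\kappa s^2/2.$$
By monotonicity this forces $D_s(w)\ge\kappa s^2/2$, a contradiction. This proves (20).

Applying (20) and its counterpart for $-\phi$, we get $\max|\phi-\chi g_L|\le L^{0.496}$ with probability at least $1-L^{-100}$. By (3), the fourth moment of this maximum is at most $L^{10}$. So the exceptional event contributes $o(1)$ to the second moment. Undoing the rescaling by $\lambda$ proves the theorem for $\beta<\infty$.

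For fixed $\lambda\ge C_0$, all estimates are uniform as $\beta\to\infty$. The integer-valued ground state is almost surely unique. Choose a subsequence along which $\chi$ converges and apply Fatou's lemma. This proves the case $\beta=\infty$. ∎
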